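# Formation of trapped surfaces from smooth small perturbations of anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that anti-de Sitter space is unstable to black hole formation in the $C^\infty$ topology. The setting is the spherically symmetric Einstein–Klein–Gordon system for a $\mathbb C^2$-valued field of conformal mass, with reflecting boundary conditions. For every $k$ we construct smooth data of size $\epsilon$ in $C^k$ which form a trapped sphere after a time $O(\epsilon^{-3}\log(1/\epsilon))$. A small boson star, oscillating in resonance with the radial light rays, blueshifts a train of very weak pulses by an arbitrary power of $1/\epsilon$. The pulses then compress one another until the last of them collapses.

## 1. Introduction

We consider a $(3+1)$-dimensional spacetime $(\mathcal M,g)$ and a field $\phi:\mathcal M\to\mathbb C^2$ solving the Einstein–Klein–Gordon system with cosmological constant $-3$:

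$$
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}-3g_{\mu\nu}=2\,\partial_\mu\phi\cdot\partial_\nu\phi-g_{\mu\nu}\big(\partial^\gamma\phi\cdot\partial_\gamma\phi-2|\phi|^2\big),\qquad \Box_g\phi+2\phi=0. \tag{1.1}
$$

The dot is the real inner product of $\mathbb C^2=\mathbb R^4$. Solutions are spherically symmetric, have a regular centre, and obey the Dirichlet condition $r\phi\to0$ at infinity, where $r$ is the area radius. The solution with $\phi=0$ is anti-de Sitter space (AdS).

### 1.1 Historical background

Dafermos and Holzegel [11] conjectured that, under reflecting boundary conditions, arbitrarily small vacuum perturbations of AdS can form black holes. Bizoń and Rostworowski [2] found numerical evidence of this behaviour for a spherically symmetric massless scalar field with smooth data. They attributed it to a resonant transfer of energy to high frequencies. Later work studied the resonant interactions [1, 4, 10], the focusing of thin shells [13], and solutions which appear to escape collapse [3, 16].

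Moschidis proved the instability for null dust with an inner mirror [17] and for massless Vlasov matter [18]. His data consist of many thin beams and are small in a scale-invariant norm of low regularity. He has also announced in lectures a low-regularity version for a scalar field. At high regularity, Kehle and Moschidis [15] proved norm inflation for a quasilinear wave equation on fixed Schwarzschild–AdS backgrounds. We know of no result in the literature which obtains a black hole from perturbations of AdS that are small in the smooth topology.

### 1.2 Smooth data

A pulse of width $\ell$ on which $\partial(r\phi)$ has size $a$ has mass about $a^2\ell$, so collapse requires $a\gtrsim1$. Smallness in $C^k$ forces $a\ll\ell^k$. The pulse must therefore be amplified by an arbitrarily large power of its initial width. We achieve this in three stages.

First, we construct, to every order in its amplitude $\epsilon$, a solution with a time-periodic metric and an attracting periodic light ray. Waves near this ray are blueshifted by the factor $e^{\epsilon^3t}$. This mechanism is known for cavities with an externally driven wall [8, 12]. Here the field has to supply the driving itself, which requires an exact resonance. We find one by varying the ratio of the two components of $\phi$. The infinitely many nondegeneracy conditions follow from the transcendence of $\log 2$.

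Second, we place a train of pulses of geometrically decreasing widths near the ray. Each pulse blueshifts those behind it. The idea of a hierarchy of beams exchanging energy is due to Moschidis [17, 18]. The blueshift accumulated over many scales along an incoming ray is the one used by Christodoulou in [6].

Third, the last pulse collapses by a short pulse argument of the kind in [5, 7].

### 1.3 Main results

In the coordinates of Section 2, a solution is described by one function $h(t,x)$, $|x|\le\pi/2$, which records the two null derivatives of $r\phi$. AdS corresponds to $h=0$. Fix a unit vector $\mathbf e\in\mathbb C^2$ and a nonzero real $f\in C_c^\infty((\frac12,1))$ with $\int f=0$ and $|f|,|f'|\le1$.

**Theorem 1.1 (Long-time existence and concentration).** *Given an integer $k\ge1$ and $\mathsf a\ge1$, there is $C$ such that the following holds for all sufficiently small $\epsilon$. There is a smooth data set with $\|h(0)\|_{C^k}\le C\epsilon$ whose solution is smooth, and has no trapped sphere of symmetry, up to a time $t_*\le C\epsilon^{-3}\log(1/\epsilon)$. At time $t_*$ there are $R,\ell>0$ and $\mathsf a'\in[\mathsf a/3,2\mathsf a]$ such that*

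$$
\epsilon^{-1}\le R/\ell\le\epsilon^{-C},\qquad R(1+\|h\|_\infty)^3\le\epsilon^2,\qquad \int_{-R}^R|h_x|+\ell\sup_{[-R,R]}|h_x|\le\epsilon^{1/2}, \tag{1.2}
$$

*and, uniformly for $0\le\tau\le1$ as $\epsilon\to0$,*

$$
h(R+\ell\tau)=h(R)+\mathsf a'f(\tau)\mathbf e+o(1). \tag{1.3}
$$

**Theorem 1.2 (Formation of trapped surfaces).** *If $\mathsf a$ is large, depending only on $f$, and $\epsilon$ is small, the development of these data contains a trapped sphere. In particular, there is a sequence of smooth data for (1.1), converging to AdS in $C^\infty$, each of which forms a trapped sphere.*

## 2. Setup

### 2.1 Choice of coordinates and the reduced equation

As in [2], write

$$
g=\frac{-N^2dt^2+dx^2}{A\cos^2x}+\tan^2x\;g_{\mathbb S^2},\qquad N(t,\pi/2)=1 .
$$

Extend $\psi=r\phi$ oddly in $x$, extend $A,N$ evenly, and set $h=\psi_x+\psi_t/N$. By the boundary condition, $h$ is a function of mean zero on $\mathbb T=\mathbb R/\pi\mathbb Z$, which we represent by $[-\frac\pi2,\frac\pi2]$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the real inner product and norm of $L^2(\mathbb T)$. Define

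$$
\chi_h=\frac1{\sin2x}\int_{-x}^xh,\quad y_h=h-\chi_h,\quad z_h=\chi_h\sin x,\quad \rho_h=\tfrac12\big(|y_h(x)|^2+|y_h(-x)|^2\big).
$$

Thus $\psi=\chi_h\sin x\cos x$. Put $\nu=\cos^3x/\sin x$, so that $-\nu'=\cot^2x+2\cos^2x$. Write $A=1-\nu m$ and $n=N/A$. Then $m$ is twice the renormalized Hawking mass. The constraints are $m_x=A\rho_h-2|z_h|^2$ and $n_x=\nu\rho_hn$, that is,

$$
n=\exp\Big(-\int_{|x|}^{\pi/2}\nu\rho_h\Big),\qquad nm=\int_0^xn(\rho_h-2|z_h|^2),\qquad N=n-\nu nm . \tag{2.1}
$$

Consequently

$$
\Gamma:=N_x/N=A^{-1}\big(-\nu'm+2\nu|z_h|^2\big). \tag{2.2}
$$

System (1.1) reduces to

$$
h_t=F(h):=Nh_x+N_xy_h+2nm\chi_h\cos^2x . \tag{2.3}
$$

The characteristics $\dot x=-N$ are the radial light rays. They are incoming for $x>0$ and outgoing for $x<0$.

For $h$ of mean zero, Hardy's inequality and Cauchy–Schwarz give

$$
\|\chi_h\|\lesssim\|h\|,\qquad |\sin2x||\chi_h|^2\lesssim\|h\|^2,\qquad \|\chi_h\|_\infty\lesssim\|h\|_\infty .
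$$

If $\bar h(x)$ is the mean of $h$ over $[-x,x]$, then $|\chi_h-\bar h|\lesssim x^2|\chi_h|$. Differentiation in $x$ shows that

$$
\int_{-x}^x|h-\bar h|^2=\min_{c\in\mathbb C^2}\int_{-x}^x|h-c|^2\quad(x>0),\qquad \partial_x\chi_h=\frac{y_h(x)+y_h(-x)}{\sin2x}+2\chi_h\tan x . \tag{2.4}
$$

### 2.2 Hamiltonian structure

Let $M(h)=m(\pi/2)$. Varying the constraint for $m$ gives

$$
dM(h)\xi=\int_{\mathbb T}\big(Ny_h\cdot y_\xi-2n\,z_h\cdot z_\xi\big). \tag{2.5}
$$

An integration by parts shows that $F=\partial_x\nabla M$, so $M$ is conserved. The quadratic Taylor terms of $m$ and $N$ are

$$
m^{(2)}=\tfrac12\int_{-x}^x|h|^2-\tfrac12|\chi_h|^2\sin2x,\qquad N^{(2)}=-\int_{|x|}^{\pi/2}\big(-\nu'm^{(2)}+2|\psi|^2\cot x\big).
$$

Moreover $M=\frac12\|h\|^2+M_4+\dots$, where

$$
M_4=-\int_0^{\pi/2}\Big(-\tfrac12\nu'(m^{(2)})^2+2m^{(2)}|\psi|^2\cot x\Big). \tag{2.6}
$$

Correspondingly $F=\partial_x+F_3+F_5+\dots$.

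### 2.3 Local theory

A *smooth data set* is an $h\in C^\infty([-\frac\pi2,\frac\pi2])$ of mean zero such that every $\partial_t^jh$, computed from (2.3) with $M$ constant, has the same value at $\pm\frac\pi2$. Both $N-1$ and the last two terms of (2.3) vanish to second order at these points. The $j$-th compatibility condition therefore reads

$$
\partial_x^jh(\tfrac\pi2)-\partial_x^jh(-\tfrac\pi2)=\text{a polynomial in $M$ and the derivatives of order $<j$ at }\pm\tfrac\pi2 . \tag{2.7}
$$

Well-posedness for such systems is proved in [14]. In our gauge it is elementary. For $h\in C^1(\mathbb T)$ we have $y_h=O(x)$, and $(N/\nu)_x\ge n(1/\nu)_x$ gives $N\ge n(0)>0$. On bounded subsets of $C^1(\mathbb T)$, the functions $N$, $N_x$ and $W=(Nh)_x-F(h)$ depend on $h$ in a Lipschitz way, both in $C^0$ and in $C^1$.

Iterating $h_t=(Nh)_x-W$ along characteristics gives a unique local solution. It depends continuously on the data and continues while $\|h\|_{C^1}$ stays bounded. Commuting with $\partial_t$ shows that smooth data stay smooth. Since $A>0$, no sphere of symmetry in these coordinates is trapped.

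## 3. An approximate solution with an attracting light ray

### 3.1 The resonant interactions

Let $S_j(\tau)=\sin(j\tau)/j$ and $S_0(\tau)=\tau$. For $j,j+d\ne0$ put

$$
\mathfrak p_{d,j}=S_jS_{j+d}/\sin\tau,\qquad \mathfrak m_{d,j}=S_d-\mathfrak p_{d,j}.
$$

We also allow $j=\infty$, with $\mathfrak p_{d,\infty}=0$. Define the symmetric kernel

$$
K_d(j,l)=\frac1{2\pi}\int_0^\pi\Big[\cot^2\tfrac\tau2\;\mathfrak m_{d,j}\mathfrak m_{d,l}+(1+\cos\tau)\big(S_d^2-\mathfrak p_{d,j}\mathfrak p_{d,l}\big)\Big]d\tau .
$$

Consider a free wave $h=\sum_{j\ne0}g_je^{2ij(t+x)}$, and let $R_{d,j}=\sum_{c=1}^2\overline{g^c_j}\,g^c_{j+d}$. Then

$$
m^{(2)}=\tfrac12\sum R_{d,j}e^{2idt}\mathfrak m_{d,j}(2x),\qquad |\psi|^2=\tfrac14\sin2x\sum R_{d,j}e^{2idt}\mathfrak p_{d,j}(2x).
$$

By (2.6), the time average of $M_4$ is $-\frac\pi8\sum K_d(j,l)R_{d,j}\overline{R_{d,l}}$. Hence the coefficient of $e^{2ij(t+x)}$ in $F_3(h)$ is

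$$
-ij\sum_{d,l}K_d(j,l)\overline{R_{d,l}}\;g_{j+d}. \tag{3.1}
$$

By Fubini's theorem, the mean of $N^{(2)}$ along the ray $2(t+x)=\varphi$ is

$$
-\tfrac12\sum_{d,l}K_d(\infty,l)R_{d,l}e^{id\varphi}. \tag{3.2}
$$

Set $b_j=\int_0^1t^{2j}(1+t)^{-2}dt$. This number lies in $-2j\log2+\mathbb Q$.

**Lemma 3.1.** *For $d\ge1$ all $K_d(j,l)$ are rational, and*

$$
K_d(j,l)=\frac1d-\frac1{j+d}-\frac{2j^2+1}{6(j+d)\,l(l+d)}\qquad(1\le j\le l\le\infty).
$$

*For $d\ge2$ we have $K_d(1-d,1)=0$ and $(d-1)K_d(1-d,1-d)=\frac1d-\frac1{2(d-1)}$. For $j,l\ge1$,*

$$
w_{l,j}:=j\big(K_0(\infty,l)-K_0(j,l)\big)=\begin{cases}-b_j+\dfrac{2l^2+1}{6lj},&j\ge l,\\[2mm]1-b_j-\dfrac jl+\dfrac{2j^2+1}{6l^2},&j\le l.\end{cases}
$$

*Proof.* For positive integers $a,b,j$ and $d\ge0$,

$$
\int_0^\pi\csc^2\tfrac\tau2\,\sin a\tau\sin b\tau\,d\tau=2\pi\min(a,b),\qquad \mathfrak p_{d,j}=\frac1{j(j+d)}\sum_{i=1}^j\sin\big((d-1+2i)\tau\big).
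$$

Since $S_{-j}=S_j$, every $\mathfrak p_{d,j}$ is a rational sine polynomial whose frequencies have parity opposite to $d$. For $d\ge1$ this gives

$$
2\pi K_d(j,l)=\int_0^\pi\csc^2\tfrac\tau2\;\mathfrak m_{d,j}\mathfrak m_{d,l}-2\int_0^\pi\mathfrak p_{d,j}\mathfrak p_{d,l}.
$$

The formulas for $d\ge1$ now follow from $\mathfrak p_{d,1-d}=S_{d-1}$ and

$$
\sum_{i\le j,\ i'\le l}\big(d-1+2\min(i,i')\big)=jl(j+d)-\tfrac13j(j^2-1)\qquad(j\le l).
$$

For $d=0$, the same sum shows that the terms containing $\mathfrak p_{0,j}\mathfrak p_{0,l}$ contribute $\frac1l-\frac{2j^2+1}{6jl^2}$ when $j\le l$. Inserting the sine series of $\tau$ gives, for odd $b$,

$$
\frac1{2\pi}\int_0^\pi\tau\cot^2\tfrac\tau2\,\sin b\tau\,d\tau=2-\frac1{2b}-2b\int_0^1\frac{t^b}{1+t}dt .
$$

By induction, the sum over $b=1,3,\dots,2j-1$ is $\frac j2+2j^2\int_0^1\frac{t^{2j}}{1+t}dt=j(1-b_j)$. Thus $\frac1{2\pi}\int\tau\cot^2\frac\tau2\,\mathfrak p_{0,j}=(1-b_j)/j$, which gives $w_{l,j}$. ∎

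### 3.2 A resonance with the light rays

Let $J_1=1$, $J_2=J$ and $\mathsf J=\operatorname{diag}(J_1,J_2)$. Let $\mathcal V^j$ consist of the finite sums $\sum_de^{id\theta}u_d(x)$, where $u_d\in C^j(\mathbb T;\mathbb C^2)$ has mean zero and is smooth on $[-\frac\pi2,\frac\pi2]$. The Taylor terms of $F$ map $\mathcal V^2$ to $\mathcal V^1$. So does

$$
L_0=2\partial_\theta+2i\mathsf J-\partial_x .
$$

Its kernel $\mathcal K$ consists of the functions with components $\sum_du^c_d\,e^{id\theta+2i(J_c+d)x}$. Its range is the kernel of the orthogonal projection $\Pi:\mathcal V^1\to\mathcal K$.

For $0<\zeta<1$ and a real parameter $b$, set $\zeta_1=1-\zeta$, $\zeta_2=\zeta$ and

$$
P_1^c=\sqrt{\zeta_c}\,e^{2iJ_cx},\qquad \omega^{(2)}_c=-J_c\sum_{c'}\zeta_{c'}K_0(J_c,J_{c'}),\qquad \Omega^{(2)}=-b-\sum_c\zeta_cK_0(\infty,J_c).
$$

By (3.1), $\Pi F_3(P_1)=i\omega^{(2)}P_1$. Consider the real-linear operator

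$$
L_2=\Omega^{(2)}\partial_\theta+i\omega^{(2)}-dF_3(P_1).
$$

The operator $\Pi L_2$ preserves each block of $\mathcal K$ formed by the harmonics $\pm d$. On the block $d=0$ it is nilpotent, since it annihilates imaginary coefficients and maps real ones to imaginary ones.

For $d\ge1$ use the coordinates $\varrho_{c,+}=\sqrt{\zeta_c}\,u^c_d$ and $\varrho_{c,-}=\sqrt{\zeta_c}\,\overline{u^c_{-d}}$. Attach to them the indices $l=J_c$ and $l=J_c-d$ respectively, and omit a coordinate if $l=0$. Linearizing (3.1) shows that $\Pi L_2$ acts as $i\mathsf B_d$, where

$$
(\mathsf B_d\varrho)_{c,\pm}=(\varpi_{l+d}-\varpi_l-db)\varrho_{c,\pm}\pm(J_c\pm d)\zeta_c\sum_{l'}K_d(l,l')\varrho_{l'} . \tag{3.3}
$$

The sum runs over all coordinates, and $\varpi_j=-\operatorname{sgn}(j)\sum_c\zeta_cw_{J_c,|j|}$. Formula (3.3) also defines $\mathsf B_d$ at $\zeta=0,1$.

**Proposition 3.2.** *There are $J$ and $\zeta\in(0,1)$ such that the following hold for $b=0$.*

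1. *Zero is an algebraically simple eigenvalue of $\mathsf B_1$. It has a real eigenvector $\varrho$ with $\sum_lK_1(\infty,l)\varrho_l=\frac12$.*
2. *$\mathsf B_d$ is invertible for every $d\ge2$.*
3. *Each $\mathsf B_d^2$ shares an eigenvalue with only finitely many $\mathsf B_{d'}^2$.*

*Proof. Step 1: the case $\zeta=0$.* The sequence

$$
w_j:=w_{1,j}=\int_0^1t^{2j-1}\Big(1-\frac t{(1+t)^2}\Big)dt
$$

is positive, decreasing and strictly convex, with $w_1=2\log2-1$. At $\zeta=0$ the matrix $\mathsf B_d$ is triangular. Its diagonal entries are $-db$ plus the following numbers:

| coordinate | entry |
|---|---|
| $(1,+)$ | $d\,c_d:=w_1+b_{d+1}+\frac1{d(d+1)}$ |
| $(1,-)$ | $-w_1-w_{d-1}+\frac1d-\frac1{2(d-1)}<0$ |
| $(2,+)$ | $w_J-w_{J+d}$ |
| $(2,-)$ | $w_{J-d}-w_J$ if $d<J$, and $-w_J-w_{d-J}$ if $d>J$ |

Thus $\det\mathsf B_1$ has three distinct positive roots in $b$:

$$
c_1=w_1-w_2+\tfrac34,\qquad c_-=w_{J-1}-w_J,\qquad c_+=w_J-w_{J+1}.
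$$

The sequence $c_d$ decreases. Together with convexity, this shows that for $d\ge2$ none of these roots is a root of $\det\mathsf B_d$, unless $c_d=c_\pm$.

We exclude this by the choice of $J$. Expanding the integrals at $t=1$ gives constants $\gamma_0,\gamma_1,\gamma_2$ with

$$
w_1/c_d=d+\gamma_0+o(1),\qquad w_1/c_+=\tfrac83w_1J^2+\gamma_1J+\gamma_2+o(1).
$$

Since $w_1$ is irrational, Weyl's theorem says that the quadratic polynomial is equidistributed modulo one. Hence the set of $J$ for which $c_+$ equals some $c_d$ has density zero. Choose a large $J$ such that neither $J$ nor $J-1$ belongs to it.

At each of the three roots, $\sum_lK_1(\infty,l)\varrho_l$ is nonzero on the kernel of $\mathsf B_1$. Indeed, at $b=c_1$ it equals $\frac12$ on the coordinate vector $(1,+)$. At $b=c_\pm$, normalize $\varrho_{2,\pm}=1$. The sum is then

$$
\frac l{l+1}-\frac{K_1(1,l)}{c_1-c_\pm}=1-\frac1{2c_1}+O(J^{-1})>0 .
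$$

*Step 2: existence of the resonance.* Let $b=0$. At $\zeta=0$ we have $\det\mathsf B_1=c_1c_-c_+>0$. At $\zeta=1$ the determinant is the product of

$$
w_{J,1}-w_{J,2}=b_2-b_1+O(J^{-1})<0
$$

and

$$
\Delta=A_-A_++(J+1)K_{++}A_--(J-1)K_{--}A_+-(J^2-1)(K_{--}K_{++}-K_{-+}^2).
$$

Here $A_-=w_{J,J-1}-w_{J,J}$ and $A_+=w_{J,J}-w_{J,J+1}$, while the subscripts $-,+$ on $K=K_1$ stand for the arguments $J-1,J$. Lemma 3.1 gives

$$
A_\pm=\frac1{3J}+O(J^{-2}),\qquad A_--A_+=\frac2{3J^2}+O(J^{-3}),\qquad K_{-+}=1+O(J^{-1}),
$$

$$
K_{\pm\pm}-K_{-+}=O(J^{-2}),\qquad K_{--}+K_{++}-2K_{-+}=\frac2{3J^3}+O(J^{-4}).
$$

Therefore $\Delta=\frac4{3J}-\frac2{3J}+O(J^{-2})>0$. So $\det\mathsf B_1$ changes sign and vanishes at some $\zeta_0\in(0,1)$.

*Step 3: nondegeneracy.* Put $B=b+2\log2$. By Lemma 3.1, all entries of all $\mathsf B_d$ lie in $\mathbb Q[\zeta,B]$. The polynomial $-\det\mathsf B_1$ is monic in $B$ and vanishes at $(\zeta_0,2\log2)$. Since $\log2$ is transcendental, so is $\zeta_0$.

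Let $\mathfrak q(\zeta,B)$ be a monic irreducible factor which vanishes at this point. It gives the minimal polynomial of $2\log2$ over $\mathbb Q(\zeta_0)$. Hence it divides every polynomial in $\mathbb Q[\zeta,B]$ which vanishes there. Every such polynomial must then vanish at $\zeta=0$ and a fixed root of $\mathfrak q(0,\cdot)$. That root corresponds to one of the values $b=c_1,c_\pm$.

Apply this to each of the following:

- the derivative $\partial_B\det\mathsf B_1$;
- the maximal minors of $\mathsf B_1$ with the row $K_1(\infty,\cdot)$ appended;
- the determinants $\det\mathsf B_d$ for $d\ge2$;
- the resultant of the characteristic polynomials of $\mathsf B_d^2$ and $\mathsf B_{d'}^2$.

Step 1 then gives assertions 1 and 2. It also gives assertion 3, because at $\zeta=0$ the eigenvalues of $\mathsf B_{d'}$ are $-d'b+O(1)$ with $b>0$. ∎

We fix these $J$ and $\zeta$, and set $b=0$.

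### 3.3 Expansions to all orders

The next construction is a Poincaré–Lindstedt expansion, as in [16]. Its convergence is not needed.

**Proposition 3.3.** *For every $L$ there are $P=\epsilon P_1+\epsilon^2P_2+\dots\in\mathcal V^2$, a real diagonal matrix $\omega=2\mathsf J+O(\epsilon^2)$ and a real $\Omega=2+\epsilon^2\Omega^{(2)}+O(\epsilon^4)$ such that*

$$
\mathsf r:=\Omega P_\theta+i\omega P-F(P)=O(\epsilon^L)
$$

*with all derivatives. Moreover $N(P)=1+\epsilon^2N_2(x)+\epsilon^3N_3(\theta,x)+O(\epsilon^4)$, where $N_3$ contains only the harmonics $e^{\pm i\theta}$ and*

$$
\frac1\pi\int_{\mathbb T}N_2=\tfrac12\Omega^{(2)},\qquad \frac1\pi\int_{\mathbb T}N_3(\varphi-2x,x)\,dx=-\tfrac12\cos\varphi . \tag{3.4}
$$

*Proof.* We seek $\omega$ and $\Omega$ as series in $\epsilon^2$. We require that $P_j$ contain only harmonics $d\equiv j-1\pmod2$ and that $P_j(-\theta,-x)=\overline{P_j(\theta,x)}$. The equation respects both conditions. By the second, $\Pi P_j$ has real coefficients and the projected equations have imaginary ones.

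Let $P_2\in\mathcal K$ correspond to the eigenvector $\varrho$ of Proposition 3.2. The equation at order $\epsilon^{j+2}$ determines $(1-\Pi)P_{j+2}$, provided its projection on $\mathcal K$ vanishes. This is the case for $j=1,2$. For $j\ge3$ the condition is

$$
\Pi L_2\Pi P_j+i\omega^{(j+1)}P_1+\Omega^{(j)}\partial_\theta P_2=\text{terms already determined}.
$$

In the blocks $d\ge2$ we invert $\mathsf B_d$. For odd $j$, the block $d=0$ determines $\omega^{(j+1)}$. For even $j$, the block $d=1$ is solved by choosing $\Omega^{(j)}$, since $\varrho$ spans a complement of the range of $\mathsf B_1$. Now truncate the series. Formula (3.4) follows from (3.2). ∎

**Proposition 3.4.** *Given $d_*$, there is a subspace $\mathcal K_*\subset\mathcal K$ of finite dimension $D$, containing all blocks $d\le d_*$, with the following property. For every $L$ there are $\xi_1,\dots,\xi_D\in\mathcal V^2$, equal to a fixed real basis of $\mathcal K_*$ up to $O(\epsilon)$, and a real matrix $\mathsf A=O(\epsilon^2)$, such that*

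$$
\big(\Omega\partial_\theta+i\omega-dF(P)\big)\xi_j=\sum_l\mathsf A_{jl}\xi_l+O(\epsilon^L).
$$

*Proof.* Let $\mathcal K_*$ be the sum of the real generalized eigenspaces of $\Pi L_2$ for the eigenvalues occurring in blocks $d\le d_*$. It is finite dimensional by Proposition 3.2. It has an invariant complement $\mathcal K'$ with no eigenvalue in common.

We seek a map $\Xi=\sum\epsilon^j\Xi_j:\mathcal K_*\to\mathcal V^2$, with $\Xi_0$ the inclusion, which intertwines the operator with a series $\sum_{j\ge2}\epsilon^j\mathsf A_j$. Here $\mathsf A_2=\Pi L_2|_{\mathcal K_*}$. The equation at order $\epsilon^{j+2}$, $j\ge1$, is

$$
L_0\Xi_{j+2}+L_2\Xi_j-\Xi_j\mathsf A_2-\Xi_0\mathsf A_{j+2}=\text{known terms}.
$$

Its $\mathcal K'$-component is a Sylvester equation for the $\mathcal K'$-component of $\Pi\Xi_j$. It involves finitely many blocks and is solvable because the spectra are disjoint. The $\mathcal K_*$-component determines $\mathsf A_{j+2}$, and the remainder determines $(1-\Pi)\Xi_{j+2}$. ∎

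## 4. Initial data and bootstrap assumptions

From now on $P(t)$ denotes $e^{i\omega t}P(\Omega t,\cdot)$, and likewise for $\xi_j$ and $\mathsf r$. Put

$$
\mu=\epsilon^3,\qquad h=P+v,\qquad \mathbf c_j(t)=\langle\partial_x^{-1}\xi_j,v\rangle,\qquad e(x)=\int_{-|x|}^{|x|}|y_v|^2 .
$$

We write $\delta N=N(h)-N(P)$, and similarly for other quantities. Then

$$
v_t-Nv_x=N_xy_v+E,\qquad E=\delta N\,P_x+\delta N_x\,y_P+2\cos^2x\;\delta(nm\chi)-\mathsf r . \tag{4.1}
$$

### 4.1 Parameters

Proposition 6.2 will fix two constants $\kappa$ and $d_*$, depending only on $P_1$ and $P_2$. They determine $D$, and we set $C_1=4D+10$. We then choose, in this order, a small $\iota\ll\kappa$, a smaller $\sigma$, and large integers $Q,C_2,\lambda,L$. The amplitude $\epsilon$ is chosen last. Implicit constants do not depend on $\iota$ or on any later parameter. Set

$$
j_0=\lceil10\sigma^{-1}\log_2(1/\epsilon)\rceil,\quad j_1=(Q+1)j_0,\quad j_2=j_1+j_0,\quad \Theta=2^{j_2},\quad s_j=2^{-j}\Theta^{-C_2}.
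$$

Thus $\Theta$ is comparable to a fixed power of $1/\epsilon$. We require

$$
\Theta^Cs_0^{1/20}\le\epsilon^{C_1+20},\qquad \epsilon^\lambda s_{j_2}^{-k}\le\epsilon,\qquad \epsilon^{L/3}\le s_0\Theta^{-2}\epsilon^\lambda . \tag{4.2}
$$

Here $\Theta^C$ stands for any of the absolute powers of $\Theta$ occurring below. We work at times $t\le T:=\mu^{-1}\log(2\epsilon^{-\lambda})$. Note that $T\le\epsilon^{-4}$.

### 4.2 The data

Let $\mathcal Z$ be the set of pairs $(p,\mathbf b)$ with $\Theta^{-2}\epsilon^\lambda\le p\le\epsilon^\lambda$ and $\mathbf b$ in the closed unit ball of $\mathbb R^D$. Define

$$
a_j(0)=p\,2^{-\sigma|j-j_0|}\quad(0\le j\le j_1),\qquad a_j(0)=a_{j_1}(0)\,2^{\sigma(j-j_1)}\quad(j_1\le j\le j_2),
$$

$$
v_{\rm pulse}(\tfrac\pi4+s)=\sum_{j<j_1}a_j(0)f(-s/s_j)\,\mathbf e+a_{j_2}(0)f(s/s_{j_2})\,\mathbf e .
$$

The first $j_1$ pulses travel ahead of the ray $s=0$. The last one travels behind it.

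**Lemma 4.1.** *There are smooth data sets $h(0)=P(0)+v_{\rm pulse}+v_{\rm cor}$, continuous in $(p,\mathbf b)\in\mathcal Z$, such that*

$$
\mathbf c(0)=\epsilon^{C_1+1}a_0(0)\,\mathbf b,\qquad \|v_{\rm cor}\|_{C^k}+\|v(0)\|\le\epsilon^{C_1+1/2}a_0(0).
$$

*In particular $\|h(0)\|_{C^k}\le C_k\epsilon$.*

*Proof.* Let $M_0=M(P(0))$. For $M'$ near $M_0$, we correct the derivatives of $P(0)$ at $\frac\pi2$ recursively so that (2.7) holds with mass $M'$. The corrections are polynomials in $M'$. Each is $O(\epsilon^L)$ at $M'=M_0$, because $P$ satisfies the boundary condition exactly and (2.3) up to $\mathsf r$.

Borel's construction realizes them by a smooth function $u(M')$ of mean zero. Using fixed cutoffs in the first $k+1$ terms and rapidly shrinking ones afterwards, we obtain $\|u(M_0)\|_{C^k}=O(\epsilon^L)$ and $\|\partial_{M'}u\|_{C^k}=O(1)$.

Choose fixed mean-zero functions $u_1,\dots,u_D\in C_c^\infty((-\frac\pi2,\frac\pi2))$ on which the functionals $\mathbf c_j(0)$ form an invertible matrix at $\epsilon=0$. Take $v_{\rm cor}=u(M')+\sum\gamma_ju_j$, with the $\gamma_j$ determined by the required value of $\mathbf c(0)$.

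It remains to solve $M'=M(h(0))$. By (2.5), $\|dM\|\lesssim\epsilon$, so this is a contraction. The bounds follow from $\|v_{\rm pulse}\|\lesssim ps_0^{1/2}$ and (4.2). ∎

### 4.3 Bootstrap assumptions

Let $X(t,s)$ be the ray with $X(0,s)=\frac\pi4+s$, and let $X_0=X(t,0)$. Divide the labels into the zones

$$
Z_{\rm out}=\{|s|\ge s_0\},\qquad Z_j=\{s_{j+1}\le|s|\le s_j\}\quad(j<j_2),\qquad Z_{j_2}=\{|s|\le s_{j_2}\}.
$$

We use the same names for their images under $X(t,\cdot)$. A *pass* is a time interval during which $X_0$ runs from $\frac\pi2$ to $-\frac\pi2$. The first pass begins at $\frac\pi4$.

The leading part of $\Gamma$ produced by the pulses is

$$
\Gamma^*(x)=\frac1{Ax^2}\int_0^xA\rho_v .
$$

It has the sign of $x$. Define the logarithmic blueshift $\beta_j$, the width $\ell_j$ and the amplitude $a_j$ at scale $j$ by $\beta_j(0)=0$ and

$$
\dot\beta_j=\mu+(N\Gamma^*)(X_0)(\vartheta_j-\vartheta_0),\qquad \ell_j=s_je^{-\beta_j},\qquad a_j=a_j(0)e^{\beta_j}, \tag{4.3}
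$$

where $\vartheta_j=\min\{1,(|X_0|/\ell_j-1)_+\}$. In particular

$$
\alpha(t):=a_0(t)=a_0(0)e^{\mu t}\le2\epsilon^{10}.
$$

With $\langle\xi\rangle=(1+\xi^2)^{1/2}$, we measure the accumulated self-interaction at scale $j$ by

$$
q_j=a_j^2\langle X_0/\ell_j\rangle^{-1/4}\cos X_0,\qquad I_j(t)=\sum_{\text{passes}}\ \sup_{\text{pass}\,\cap\,[0,t]}q_j .
$$

The factor $\cos X_0$ makes $I_j$ continuous. The bootstrap assumption is $\Lambda(t)\le2$, where

$$
\Lambda(t)=\sup_{[0,t]}\max\Big\{\frac{\|v\|}{\epsilon^{C_1}\alpha},\ \ \max_j\frac{I_j}\iota,\ \ \frac{2^{\sigma j_0}a_{j_1}}{\mathsf a}\Big\}. \tag{4.4}
$$

Initially $\Lambda(0)=o(1)$.

## 5. Scale-invariant estimates on the pulses

### 5.1 Transport estimates

**Proposition 5.1.** *As long as $t\le T$ and $\Lambda\le2$, we have on $Z_j$*

$$
|\log X_s+\beta_j|\lesssim I_j+\epsilon^{1/2},\qquad \big|X_s^2v_x(t,X)-v_x(0,\tfrac\pi4+s)\big|\lesssim(I_j+\epsilon)\frac{a_j(0)}{s_j}. \tag{5.1}
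$$

*Moreover $|v|+\ell_0|v_x|\lesssim\epsilon\alpha$ on $Z_{\rm out}$, and*

$$
e(x)\lesssim\iota|x|,\qquad \Omega t+2X_0=\tfrac\pi2+O(\epsilon)\pmod{2\pi}. \tag{5.2}
$$

*In particular the solution can be continued.*

*Proof.* By continuity we may assume the weaker bounds

$$
|\log X_s+\beta_j|\le10^{-2}\ \text{ and }\ |v_x|\le2a_j/\ell_j\ \text{ on }Z_j,\qquad |v|+\ell_0|v_x|\le\alpha\ \text{ on }Z_{\rm out}. \tag{5.3}
$$

*Step 1: consequences of (5.3).* Adjacent zones share a label, so $|\beta_{j+1}-\beta_j|\le\frac1{50}$. Hence $a_j/\ell_j$ increases with $j$, and

$$
a_l/a_j\le\max(\ell_l/\ell_j,\ \ell_j/\ell_l)^{1/20}.
$$

The rays $\pm s_j$ lie at distance between $0.9\ell_j$ and $1.1\ell_j$ from $X_0$. Summing over the zones gives, for all $x$,

$$
|v(x)-v(X(t,s_j))|\lesssim a_j\Big[\Big(\frac{|x-X_0|}{\ell_j}\Big)^{1/20}+\Big(\frac{\ell_j}{|x-X_0|}\Big)^{1/20}\Big]. \tag{5.4}
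$$

The first term in the bracket can be replaced by $1$ if $j=0$, and the second if $j=j_2$. In particular $V:=\|v\|_\infty\le\Theta\alpha$, and also $\|v_x\|_\infty\le\Theta^2\alpha/\ell_0$. By (2.4) and (5.4),

$$
e(x)\lesssim a_j^2|x|\qquad\text{if }\max(|x|,|X_0|)\approx\ell_j . \tag{5.5}
$$

For $j=0$ the maximum may be larger, and for $j=j_2$ it may be smaller. In all these cases $a_j^2\lesssim q_j+\alpha^2\lesssim\iota$. This proves the first part of (5.2). From (2.1) and (2.2) we get

$$
|A-1|+|x\Gamma|+|x\Gamma^*|\lesssim\iota,\qquad |\Gamma^*|\approx e(x)/x^2,\qquad |\Gamma-\Gamma^*|\le\Theta^C . \tag{5.6}
$$

Thus $N\lesssim1$, the values of $N$ at comparable $|x|$ are comparable, and $N(x)|x|^{-1/2}$ decreases in $|x|$.

Consider a ray with $|X-X_0|\le2\ell_j$. The second term of $\dot\beta_j$ vanishes unless $|X|\le3|X_0|$, so $|X\dot\beta_j|\lesssim\iota N(X)$. Therefore

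$$
\frac d{dt}\frac X{\ell_j}\approx-\frac{N(X)}{\ell_j}. \tag{5.7}
$$

*Step 2: the outer zone and the ray $X_0$.* Call $(t,x)$ *far* if $\max(|x|,|X_0|)\ge\ell_0/4$. Every point of $Z_{\rm out}$ is far. At far points, (5.3) and (5.4) give

$$
|\chi_v\cos x|\lesssim\alpha,\qquad e(x)\lesssim\alpha^2|x|\min(1,|x|/\ell_0)^2 .
$$

Subtracting the constraints gives $|\delta m|\lesssim e(x)+|x|^{3/2}\|v\|$. By (2.2), at far points,

$$
|\delta\Gamma|\lesssim G\cos^2x,\qquad G=\frac{\alpha^2}{|x|+\ell_0}+\frac{\|v\|}{|x|^{1/2}},\qquad \int_{\mathbb T}G\le\epsilon^9\alpha .
$$

A far point remains far when $|x|$ increases. Integrating from the boundary, we obtain

$$
|\delta N|+|\delta n|\lesssim\epsilon^9\alpha,\qquad |\delta N_x|+|N_x\chi_v|+|E|\lesssim G+\epsilon^9\alpha . \tag{5.8}
$$

Also $N(x)\gtrsim(|x|/\ell_0)^{1/2}$ for $|x|\le\ell_0$. So $X_0$ spends a time $O(\ell_0)$ per pass in $|x|\le2\ell_0$.

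Let $\varphi=\Omega t+2X$ along an outer ray. Over a time interval of length $\pi$, the ray differs from a ray of unit speed by $O(\epsilon^2)$. Hence (3.4) and (5.8) give

$$
\varphi(t+\pi)-\varphi(t)=\pi\mu\cos\varphi(t)+O(\epsilon^4),\qquad \int_t^{t+\pi}N_x(X)=\pi\mu\sin\varphi(t)+O(\epsilon^4).
$$

The same holds for $X_0$ if $N_x$ is replaced by $N_x\vartheta_0$. For that ray $\varphi(0)=\frac\pi2$, which is an attracting zero of the cosine. This proves the second part of (5.2), and also

$$
\int_0^tN_x(X_0)\vartheta_0=\mu t+O(\epsilon^{1/2}). \tag{5.9}
$$

Since $\frac d{dt}\log X_s=-N_x$, outer rays satisfy $X_s(t')/X_s(t)\le2e^{\mu(t-t')}$ for $t'\le t$. By (4.1),

$$
\frac d{dt}(X_sv)=X_s(E-N_x\chi_v).
$$

Together with (5.8) and $T\le\epsilon^{-4}$, this gives $|v|\lesssim\epsilon\alpha$ on $Z_{\rm out}$.

*Step 3: the derivative of $v$.* Along any ray,

$$
\frac d{dt}(X_s^2v_x)=X_s^2\,\mathcal S,\qquad \mathcal S=N_{xx}y_v-N_x\partial_x\chi_v+E_x .
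$$

Put $Y=|y_v(x)|+|y_v(-x)|+(e(x)/|x|)^{1/2}+|x|V$. The constraint for $m$ gives

$$
|m/x|+|m_x|\lesssim Y^2+x^2,\qquad |\delta m/x|+|\delta m_x|\lesssim\Theta^CY .
$$

Differentiating (2.2) and using (2.4) and (5.6), we find

$$
|N_x|\lesssim N\Big(\frac{Y^2}{|x|}+|x|\Big)\cos^2x,\qquad |N_{xx}|\lesssim N\Big(\frac{Y^2}{x^2}+1\Big),\qquad |\partial_x\chi_v|\cos x\lesssim\frac Y{|x|}, \tag{5.10}
$$

and $|x\,\delta\Gamma|+|x^2\delta\Gamma_x|\lesssim\Theta^CY$. Since $|y_P|\lesssim|x|$, it follows that

$$
|E_x|\lesssim\Theta^C\Big(\alpha+\frac{NY}{|x|}+\int_{|x|}^{\pi/2}\frac{Y(x')}{x'}dx'\Big).
$$

The crude bound $Y\lesssim\Theta^2\alpha\min(1,|x|/\ell_0)$ now gives

$$
|\mathcal S|\lesssim\frac{NY^3}{x^2}+\Theta^C\alpha\,\ell_0^{-1/2}\big(1+N|x|^{-1/2}\big). \tag{5.11}
$$

Divide the last term by $a_j/\ell_j\ge\alpha/\ell_0$ and integrate along a ray. The result is $O(\Theta^Cs_0^{1/2}T)$, which is less than $\epsilon$.

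For the first term, (5.4) and (4.2) give

$$
Y\lesssim a_j\Big[\langle x/\ell_j\rangle^{1/20}+\sum_\pm\Big(\frac{\ell_j}{|x\pm X_0|}\Big)^{1/20}\Big]\qquad\text{if }|x-X_0|\le2\ell_j . \tag{5.12}
$$

On $Z_j$ the term containing $|x-X_0|$ can be omitted. If in addition $|x|\le\ell_j/10$, then $|v_x|\lesssim a_j/\ell_j$ on all of $[-|x|,|x|]$, so

$$
Y\lesssim a_j|x|/\ell_j. \tag{5.13}
$$

With $\xi=X/\ell_j$ and $\xi'=(X+X_0)/\ell_j$, we conclude that on $Z_j$

$$
\frac{\ell_j}{a_j}\cdot\frac{NY^3}{X^2}\lesssim\frac{N}{\ell_j}\,a_j^2\,\langle\xi\rangle^{-2}\big(\langle\xi\rangle^{3/20}+|\xi'|^{-3/20}\big). \tag{5.14}
$$

When $|X_0|\le1$ we have $a_j^2\lesssim q_j\langle\xi\rangle^{1/4}$. By (5.7), both $\xi$ and $\xi'$ decrease at a rate $\gtrsim N(X)/\ell_j$. The integral of (5.14) over this part of a pass is therefore $\lesssim\sup q_j$. When $|X_0|\ge1$, the first term of (5.11) is bounded by the second. Since $X_s^2a_j/\ell_j\approx a_j(0)/s_j$, the second estimate of (5.1) follows.

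On $Z_{\rm out}$, (5.14) holds with $j=0$. Here $N\approx1$, and $\alpha,\ell_0$ change by a factor $1+o(1)$ during a pass. Its integral over a pass is thus $O(\alpha^2)$. The bound for $X_s$ in Step 2 then gives $|v_x|\lesssim\epsilon\alpha/\ell_0$.

*Step 4: the Jacobian.* By (5.6), (5.9) and (4.2),

$$
\log X_s+\beta_j=\int_0^t\big(N_x(X_0)\vartheta_j-N_x(X)\big)+O(\epsilon^{1/2}).
$$

If $|X_0|\ge4\ell_j$, integrate $N_{xx}$ from $X_0$ to $X$ using (5.10) and (5.12). The integrand above is then bounded by a constant times

$$
N(X_0)\,a_j^2\ell_j^{-1}|X_0/\ell_j|^{-19/10}+\ell_j .
$$

If $|X_0|\le4\ell_j$, then (5.5), (5.6) and (5.13) bound each of its two terms by $N(a_j^2/\ell_j+\Theta^C)$. Here $N$ is evaluated on the respective ray. By (5.7), the integral is $O(I_j+\epsilon)$. This proves (5.1) and improves (5.3). ∎

### 5.2 The transfer of energy between scales

Let $t_i$ be the time in the $i$-th pass at which $X_0=\ell_{j_1}$. By (5.7) this crossing is unique and transversal. Put

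$$
i_*=\lceil\lambda\log(1/\epsilon)/(\pi\mu)\rceil,\qquad t_*=t_{i_*}.
$$

By (5.2), unless $\Lambda$ reaches $2$ first, the solution reaches $t_*$, and $e^{\mu t_*}=(1+o(1))\epsilon^{-\lambda}$. In particular $t_*<T$.

**Proposition 5.2.** *Suppose that $\Lambda(t_*)\le2$. Then:*

1. *$I_j\lesssim\sigma$ for $j\le j_1$.*
2. *$I_j\le\epsilon$ and $\beta_j-\beta_{j_1}=o(1)$ for $j_1\le j\le j_2$.*
3. *$\sup_{[0,t_*]}a_{j_1}\le2a_{j_1}(t_*)$ and $p<\epsilon^\lambda$.*

*Proof.* By (4.3),

$$
\frac d{dt}(\beta_{j+1}-\beta_j)=(N\Gamma^*)(X_0)(\vartheta_{j+1}-\vartheta_j). \tag{5.15}
$$

The last factor is nonnegative and supported where $|X_0|\approx\ell_j$. Thus (5.5)–(5.7) give $|\beta_{j+1}-\beta_j|\lesssim I_j$ for all $j<j_2$.

For $j\le j_1$ put

$$
\eta_j(i)=a_j(t_i)^2,\qquad \Sigma_j=\sum_{i\le i_*}\eta_j(i),\qquad \Sigma'_j=\sum_{i<i_*}\eta_j(i).
$$

During a pass, $\beta_j-\mu t$ increases while $X_0>0$, decreases while $X_0<0$, and is constant while $|X_0|\le\ell_j$. Hence $a_j\le2a_j(t_i)$ in the $i$-th pass, and $I_j\le4\Sigma_j$. By (5.6) we also have $a_j^2\approx\eta_j(i)$ on the support of (5.15).

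*Gain in one pass.* Let $j<j_1$. When $\ell_j\le X_0\le1.2\ell_j$, we have $\vartheta_{j+1}-\vartheta_j\ge\frac12$, and $[-X_0,X_0]$ contains the $j$-th pulse. By (5.1), $\mathbf e\cdot v_x\gtrsim a_j/\ell_j$ on an interval of length $\gtrsim\ell_j$. So (2.4) gives $e(X_0)\gtrsim a_j^2\ell_j$. The incoming half of the pass therefore contributes an amount $\approx\eta_j(i)$ to (5.15).

When $X_0\approx-\ell_j$, the interval $[X_0,-X_0]$ lies behind the ray $X_0$. There the bound (5.3) for $v_x$ improves by a factor $O(\iota)$, except on $Z_{j_2}$. Thus

$$
e(X_0)\lesssim\iota^2a_j^2\ell_j+a_{j_2}^2\ell_{j_2}\lesssim\iota^2a_j^2\ell_j,
$$

and the outgoing half contributes $O(\iota^2\eta_j(i))$.

Write $G_j(i)=(\beta_{j+1}-\beta_j)(t_i)$ and $G_j(0)=0$. The sequence $\eta_0(i)$ increases. Induction on $j$ now shows that every $\eta_j(i)$ increases with $i$, and that

$$
G_j(i)-G_j(i-1)\approx\eta_j(i),\qquad \eta_{j+1}(i)=4^{\pm\sigma}e^{2G_j(i)}\eta_j(i). \tag{5.16}
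$$

The sign is $+$ for $j<j_0$ and $-$ for $j_0\le j<j_1$.

*Smallness of the self-interaction.* For $j_0\le j<j_1$, (5.16) gives

$$
\Sigma_{j+1}\ge4^{-\sigma}\Sigma_j(1+c\,\Sigma_j)
$$

with a fixed $c>0$. If some such $\Sigma_j$ exceeded $(4^\sigma-1)/c$, so would all later ones. This is impossible, because (4.4) gives $\Sigma_{j_1}\le4i_*\mathsf a^2\epsilon^{20}$. For $j<j_0$ we have $\Sigma_j\le\Sigma_{j_0}$. Hence $\Sigma_j\lesssim\sigma$ for all $j\le j_1$, which proves assertion 1.

Assertion 3 follows from the monotonicity of $\eta_{j_1}$ and from $p^2e^{2\mu t_*}\le\eta_{j_0}(i_*)\lesssim\sigma$.

*Concentration in the last pass.* By (5.16) and monotonicity, $G_j(i_*)-G_j(i)\gtrsim\sum_{i'\ge i}\eta_j(i')$ for $i<i_*$. Also

$$
\sum_{i<i_*}\eta_j(i)\sum_{i'\ge i}\eta_j(i')\ge\tfrac12\Sigma_j'\Sigma_j,\qquad G_j(i_*)\lesssim\Sigma_j\lesssim\sigma .
$$

Therefore, for a fixed $c\in(0,1)$,

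$$
\frac{\Sigma'_{j+1}}{\eta_{j+1}(i_*)}=\sum_{i<i_*}\frac{\eta_j(i)}{\eta_j(i_*)}e^{-2(G_j(i_*)-G_j(i))}\le\frac{\Sigma'_j}{\eta_j(i_*)}e^{-2cG_j(i_*)} .
$$

Let $\mathcal G=\sum_{j<j_1}G_j(i_*)$. Iterating gives $\Sigma'_{j_1}\le i_*\eta_{j_1}(i_*)e^{-2c\mathcal G}$. On the other hand, $\eta_{j_1}(i_*)\le\min(1,4\epsilon^{20Q}e^{2\mathcal G})$. If $Q$ is large, it follows that

$$
\Sigma'_{j_1}\le i_*(4\epsilon^{20Q})^c\le\epsilon^{22}.
$$

Now let $j\ge j_1$, and assume inductively that $|\beta_j-\beta_{j_1}|\le1$. Then $a_j^2\lesssim4^{\sigma(j-j_1)}a_{j_1}^2\lesssim\epsilon^{-20}a_{j_1}^2$. So the passes before the last contribute $O(\epsilon^2)$ to $I_j$. In the last pass $X_0\ge\ell_{j_1}$, and hence

$$
q_j\lesssim4^{\sigma(j-j_1)}(\ell_j/\ell_{j_1})^{1/4}q_{j_1}\lesssim\mathsf a^2\epsilon^{20}.
$$

Thus $I_j\le\epsilon$ and $|\beta_{j+1}-\beta_{j_1}|\lesssim j_0\epsilon=o(1)$. This closes the induction and proves assertion 2. ∎

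## 6. Energy estimates

### 6.1 The relative energy

A direct Grönwall estimate would let $\|v\|$ grow at the rate $\epsilon^2$, which is much larger than $\mu$. The Hamiltonian structure removes these terms. In this subsection we assume only

$$
\|v\|\le\epsilon^{10},\qquad e(x)\le\kappa|x| . \tag{6.1}
$$

**Lemma 6.1.** *For $\xi\in C^1(\mathbb T)$ of mean zero, let $\mathcal R[\xi]=dM(h)\xi-dM(P)\xi-d^2M(P)[v,\xi]$. Then*

$$
\mathcal R[\xi]=\tfrac12d^3M_4(P)[v,v,\xi]+O(\kappa\epsilon\|v\|^2\|\xi\|_{C^1})=O(\epsilon\|v\|^2\|\xi\|_{C^1}).
$$

*Moreover*

$$
M(h)-M(P)-dM(P)v=\big(\tfrac12+O(\kappa)\big)\|v\|^2,
$$

$$
|x(N-1)|+|xN_x|\lesssim\kappa,\qquad \|x^2E\|\lesssim\kappa\|v\|+\epsilon^{L-1}.
$$

*Proof.* By (2.1), $n=n(P)e^{-u_1-u_2}$. Here $u_1$ is linear in $v$ with $|u_1|\lesssim\epsilon\|v\|$, and

$$
0\le u_2=\int_{|x|}^{\pi/2}\nu\rho_v\lesssim\frac{\|v\|^2}{|x|},\qquad \int_0^{\pi/2}u_2\rho_v=\tfrac12\int_0^{\pi/2}\nu\rho_ve\lesssim\kappa\|v\|^2 .
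$$

Inserting this in the formula for $nm$ gives

$$
\delta(nm)-d(nm)(P)v=m^{(2)}(v)+O(\kappa\|v\|^2),
$$

$$
d(nm)(P)v=dm^{(2)}(P)v+O(\epsilon^3|x|^{3/2}\|v\|).
$$

The first identity at $x=\frac\pi2$ is the assertion about $M$. Since $N=n-\nu nm$, we obtain for both $U=n$ and $U=N$

$$
|\delta U-dU^{(2)}(P)v|\lesssim\epsilon^3\|v\|+\frac{\|v\|^2}{|x|},\qquad |\delta U-dU(P)v-U^{(2)}(v)|\lesssim\frac{\kappa\|v\|^2}{x^2},
$$

where $U^{(2)}$ is the quadratic Taylor term at zero. By (2.5),

$$
\mathcal R[\xi]=\int\big(\delta N\,y_v+(\delta N-dN(P)v)\,y_P\big)\cdot y_\xi-2\int\big(\delta n\,z_v+(\delta n-dn(P)v)\,z_P\big)\cdot z_\xi .
$$

The factors $y_\xi,z_\xi=O(|x|\|\xi\|_{C^1})$ and $y_P,z_P=O(\epsilon|x|)$ cancel the singular weights. This proves the assertion about $\mathcal R$. The remaining bounds follow from (2.2) and from $|\delta(nm)|+|x\,\delta N|+|x^2\delta N_x|\lesssim\epsilon\|v\|$. ∎

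**Proposition 6.2.** *There are $\kappa$ and $d_*$, depending only on $P_1$ and $P_2$, such that while (6.1) holds,*

$$
\dot{\mathbf c}=\mathsf A\mathbf c+\mathbf f,\qquad |\mathbf f|\lesssim\|v\|^2+\epsilon^{L-1}, \tag{6.2}
$$

$$
e^{-\mu t}\|v(t)\|\lesssim\|v(0)\|+\sup_{t'\le t}e^{-\mu t'}|\mathbf c(t')|+\epsilon^{L/3}. \tag{6.3}
$$

*Proof.* Multiply $h,P,v,\xi_j,\mathsf r$ by $e^{-i\omega t}$. This changes neither $|v|$ nor $\mathbf c$. The equations become

$$
h_t=\partial_x\nabla H(h),\qquad P_t=\partial_x\nabla H(P)+\mathsf r,\qquad H(h)=M(h)-\tfrac12\langle i\omega\partial_x^{-1}h,h\rangle .
$$

By Proposition 3.4 and the symmetry of $d^2H(P)$, we have $\dot{\mathbf c}_j=(\mathsf A\mathbf c)_j-\mathcal R[\xi_j]+O(\epsilon^L)$. This proves (6.2).

Let $\mathcal E=H(h)-H(P)-dH(P)v$. Lemma 6.1 gives

$$
\mathcal E=\tfrac12\|v\|^2-\langle i\mathsf J\partial_x^{-1}v,v\rangle+O(\kappa\|v\|^2).
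$$

Since $\partial_x$ is skew,

$$
\dot{\mathcal E}=\mathcal R[P_t]-\big(dH(h)-dH(P)\big)\mathsf r .
$$

In this frame $P_t=2\epsilon^2\partial_\theta P_2+O(\epsilon^3)$, because $P_1$ does not depend on $\theta$. Hence

$$
\dot{\mathcal E}=\mu\,d^3M_4(P_1)[v,v,\partial_\theta P_2]+O(\kappa\mu\|v\|^2+\epsilon^L).
$$

In (2.6), the terms in which both copies of $v$ enter the same integral $\int_{-x}^x|h|^2$ add up to $\int\partial_\theta N_3\,|v|^2$. All other terms are sequentially weakly continuous in $v\in L^2$, by dominated convergence. They therefore form a compact quadratic form, whose dependence on $\theta$ is through $e^{\pm i\theta}$ only.

We now replace $2\partial_\theta N_3$ by its mean along rays, which is $\sin(\theta+2x)$ by (3.4). There is a real function $\Phi(\theta,x)$, containing only the harmonics $e^{\pm i\theta}$, such that

$$
(2\partial_\theta-\partial_x)\Phi=\sin(\theta+2x)-2\partial_\theta N_3 .
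$$

Adding a function of $\theta+2x$, we arrange that $\Phi_x(\theta,0)=0$. Then $\tilde\Phi=\Phi-\Phi(\theta,0)$ is $O(x^2)$, and $\tilde\Phi_x=O(x)$. By (4.1) and Lemma 6.1,

$$
\frac d{dt}\int\tilde\Phi|v|^2=\int(2\tilde\Phi_\theta-\tilde\Phi_x)|v|^2+O(\kappa\|v\|^2+\epsilon^L).
$$

Set $\mathcal F=(1+\mu\Phi(\theta,0))\mathcal E+\frac\mu2\int\tilde\Phi|v|^2$. We obtain

$$
\dot{\mathcal F}=\frac\mu2\int\sin(\theta+2x)|v|^2+\mu\mathcal Q_\theta(v)+O(\kappa\mu\|v\|^2+\epsilon^L),
$$

where $\mathcal Q_\theta$ is a combination, with bounded coefficients, of two fixed compact forms.

Fix $\kappa$ small. A compact form is bounded by $\kappa\|v\|^2$ plus a multiple of the squares of finitely many Fourier coefficients of $v$. If $d_*$ is large, these coefficients are $O(|\mathbf c|+\epsilon\|v\|)$. Thus

$$
0.45\|v\|^2\le\mathcal F+C|\mathbf c|^2,\qquad \dot{\mathcal F}\le0.55\,\mu\|v\|^2+C\mu|\mathbf c|^2+C\epsilon^L .
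$$

It follows that $\dot{\mathcal F}\le\frac32\mu\mathcal F+C\mu|\mathbf c|^2+C\epsilon^L$. Integration gives (6.3). ∎

### 6.2 Proof of Theorem 1.1

We choose $\mathbf b$ to suppress the unstable directions of $\mathsf A$ by a topological shooting argument, as for instance in [9]. We choose $p$ at the same time.

There is $\gamma\in[\mu,\mu+\epsilon^4]$ at distance $\gtrsim\epsilon^4$ from the real parts of all eigenvalues of $\mathsf A$. Let $\Pi_+$ and $\Pi_-$ be the spectral projections for real parts above and below $\gamma$. Cramer's rule and a contour integral give

$$
|e^{t\mathsf A}\Pi_-|\lesssim\epsilon^{-4D}e^{\mu t},\qquad |e^{-t\mathsf A}\Pi_+|\lesssim\epsilon^{-4D}e^{-\mu t}\qquad(0\le t\le T). \tag{6.4}
$$

For $(p,\mathbf b)\in\mathcal Z$, let $t^\sharp$ be the earlier of $t_*$ and the first time at which $\Lambda=2$. By Proposition 5.1, the solution exists slightly beyond $t^\sharp$, and (6.1) holds up to that time. Hence $|\mathbf f|\lesssim\epsilon^{2C_1}\alpha$ on $[0,t^\sharp]$. Put $\Lambda^\sharp=\Lambda(t^\sharp)$, $\varsigma=\min(1,2-\Lambda)$ and

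$$
\mathbf b'=-\frac1{\epsilon^{C_1+1}\alpha(0)}\int_0^{t^\sharp}e^{-t\mathsf A}\Pi_+\mathbf f\,\varsigma\,dt .
$$

By (6.4), $|\mathbf b'|\lesssim\epsilon^5$. Let $p'$ be the point of $[\Theta^{-2}\epsilon^\lambda,\epsilon^\lambda]$ nearest to $p+1-\Lambda^\sharp$.

The map $(p,\mathbf b)\mapsto(p',\mathbf b')$ is continuous. Where $\Lambda^\sharp<2$, this follows from continuous dependence and the transversality of the crossing at $t_*$. Where $\Lambda^\sharp=2$, nearby solutions have $\Lambda\ge2-o(1)$ from time $t^\sharp-o(1)$ on, because $\Lambda$ is nondecreasing. So $\varsigma=o(1)$ there, and continuity again follows.

By Brouwer's theorem the map has a fixed point. For this solution, as long as $\Lambda(t)\le1$,

$$
\mathbf c(t)=\int_0^te^{(t-t')\mathsf A}\Pi_-\mathbf f\,dt'-\int_t^{t^\sharp}e^{(t-t')\mathsf A}\Pi_+\mathbf f\,\varsigma\,dt'=O(\epsilon^{C_1+6}\alpha(t)).
$$

By (6.3), the first entry in (4.4) is then $o(1)$.

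We claim that $\Lambda^\sharp=1$.

- If $\Lambda^\sharp<1$, then $p=\epsilon^\lambda$ and $t^\sharp=t_*$. This contradicts Proposition 5.2.
- If $\Lambda^\sharp>1$, then $p=\Theta^{-2}\epsilon^\lambda$. So $a_j\le\Theta\alpha\le2\epsilon^{10}/\Theta$ for all $j$. All three entries in (4.4) are then $o(1)$ as long as $\Lambda\le1$, which is again a contradiction.

Thus the solution reaches $t_*$, and $\Lambda(t_*)=1$. By Proposition 5.2, the second entry in (4.4) is $O(\sigma/\iota)$, which is less than $1$. The third entry must therefore attain the value $1$. The same proposition now gives

$$
\mathsf a':=a_{j_2}(t_*)\in[\mathsf a/3,2\mathsf a].
$$

Take $R=\ell_{j_1}(t_*)=X_0(t_*)$ and $\ell=\ell_{j_2}(t_*)$. The first two bounds in (1.2) follow from Step 1 of Proposition 5.1 and from (4.2).

The interval $[-R,R]$ lies ahead of $X_0$ and meets only zones with $j\ge j_1-2$. For $j_1-2\le j<j_1$ we have $a_j\lesssim\mathsf a\epsilon^{10}$. For $j\ge j_1$ there is no pulse ahead of $X_0$, while $I_j\le\epsilon$ and $a_j\lesssim\mathsf a$. So (5.1) gives $|h_x|\lesssim\epsilon\mathsf a/\ell_j$ in each of these $O(\log(1/\epsilon))$ zones. This proves the third bound in (1.2). Finally, (5.1) on $Z_{j_2}$ and $Z_{j_2-1}$ gives (1.3). ∎

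## 7. The formation of a trapped surface

We prove Theorem 1.2, using only (1.2) and (1.3). Implicit constants in this section are independent of $\mathsf a$.

*The interior.* The future domain of dependence of $\{t=t_*,\ |x|\le R\}$ is bounded by the incoming ray from $x=R$. In this region (2.3) needs no boundary condition, and we reparametrize time so that $n(t,0)=1$.

Assume, as a bootstrap, that $\operatorname{osc}h+\ell\sup|h_x|\le3\epsilon^{1/2}$ and that $\sup|h|$ has grown by at most $1$. Then (1.2) and (2.2) give

$$
|y_h|\lesssim\epsilon^{1/2}\min(1,|x|/\ell),\qquad |m|\lesssim\epsilon|x|,\qquad |\Gamma|\lesssim\frac\epsilon{|x|+\ell},\qquad |\Gamma_x|\lesssim\frac\epsilon{(|x|+\ell)^2}. \tag{7.1}
$$

Hence $N=1+o(1)$, and along every ray $\log X_s$ changes by $o(1)$. By (2.3) and its derivative, $h$ and $\ell X_s^2h_x$ change by $O(\epsilon^{3/2}\log(R/\ell))$, where $X_s$ is now normalized at $t_*$. This closes the bootstrap. So the solution is smooth, and (7.1) holds, until the bounding ray reaches the centre.

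*The last pulse.* Rescale the metric by $\ell^{-2}$, so that $r$ and $m$ are divided by $\ell$. Introduce double null coordinates $(u,\underline u)$ with $\underline u=(x-R)/\ell$ on $t=t_*$. Write the metric as $4\varkappa r_u\,du\,d\underline u+r^2g_{\mathbb S^2}$ with $r_u<0$, and put

$$
\Psi=r\phi_{\underline u},\qquad \underline\Psi=r\phi_u/r_u,\qquad \mathcal D=r_u^{-1}\partial_u .
$$

System (1.1) becomes

$$
r_{\underline u}=\varkappa\Big(1+\ell^2r^2-\frac mr\Big),\qquad m_{\underline u}=\frac{|\Psi|^2}\varkappa-2\ell^2r^2r_{\underline u}|\phi|^2, \tag{7.2}
$$

$$
\partial_{\underline u}\log(-r_u)=\varkappa\Big(\frac m{r^2}+2\ell^2r(1+|\phi|^2)\Big),\qquad \partial_{\underline u}(r_u\underline\Psi)=-r_u\Big(\frac\Psi r+2\ell^2\varkappa r\phi\Big), \tag{7.3}
$$

$$
\mathcal D\Psi=-\frac{r_{\underline u}\underline\Psi}r-2\ell^2\varkappa r\phi,\qquad \mathcal D\log\varkappa=\frac{|\underline\Psi|^2}r . \tag{7.4}
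$$

We solve these equations in the strip $0\le\underline u\le1$, to the future of $t=t_*$. We stop at the outgoing cone $u=u_*$ on which

$$
r(u_*,0)=r_*:=\frac{\mathsf a^2}{40}\int f^2 .
$$

On $t=t_*$ we have, by (1.2) and (1.3),

$$
\varkappa=\frac1{2A}=\frac12+o(1),\qquad \Psi=\tfrac12y_h(x)=\tfrac12\mathsf a'f(\underline u)\mathbf e+o(1).
$$

On this slice and on $\underline u=0$ we have $\underline\Psi=y_h(-x)\cos^2x$. So (1.2), (1.3) and (7.1) give there

$$
|m|\lesssim\epsilon r+\mathsf a^2,\qquad |\underline\Psi|\lesssim\epsilon^{1/2}+\mathsf a/r . \tag{7.5}
$$

Assume, as a bootstrap, that $|\Psi|\le3\mathsf a$ and $\frac14\le\varkappa\le1$. By (1.2), all terms containing $\ell^2$ contribute $O(\epsilon)$. Integrate (7.2) and $\phi_{\underline u}=\Psi/r$ along outgoing rays, whose $\underline u$-length is at most $1$. This propagates the bound for $m$ and gives $|r_{\underline u}|\lesssim1$ and $r\ge r_*-O(1)$.

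Next, (7.3) shows that $\log(-r_u)$ changes by $O(1)$, and it propagates the bound for $\underline\Psi$. Finally, integrate (7.4) in $r$ along incoming rays. Since $\epsilon^{1/2}\log(R/\ell)\to0$, we find

$$
\Psi=\tfrac12\mathsf a'f(\underline u)\mathbf e+O(\mathsf a^{-1}),\qquad \varkappa=\tfrac12+O(\mathsf a^{-2}).
$$

This closes the bootstrap. As $r$ stays away from zero, the standard local theory for characteristic problems continues the solution smoothly through the whole strip.

By (7.1) and (7.2), for large $\mathsf a$,

$$
m(u_*,1)=\tfrac12\mathsf a'^2\int f^2+O(1)\ge2r_*,\qquad r(u_*,1)=r_*+O(1).
$$

Therefore $r_{\underline u}(u_*,1)<0$. Since also $r_u<0$, the sphere $(u_*,1)$ is trapped.

For the last assertion of the theorem, choose for each $k$ an amplitude so small that $\|h(0)\|_{C^k}\le1/k$. ∎

## 8. Concluding remarks

By the Raychaudhuri equation, $r$ keeps decreasing along the outgoing cone of the trapped sphere. This cone cannot reach infinity, so the sphere lies in a black hole region.

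The theorem holds for any number $n\ge4$ of real Klein–Gordon fields of conformal mass, since the additional fields can be set to zero. The two complex components are used only in Section 3, where their ratio is tuned to produce the resonance. We have not treated a single scalar field, other values of the mass, or the vacuum equations. Our data are specially constructed, and we do not decide whether generic small smooth data collapse.
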